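\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{ques}[thm]{Question}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\HH}{\mathit{HH}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\bM}{\mathbb{M}}
\newcommand{\bT}{\mathbb{T}}
\newcommand{\tw}{\mathrm{tw}}
\newcommand{\ev}{\mathrm{ev}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Perf}{Perf}

\title{Symplectic Fano six-manifolds from K3 pencils}
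\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{The symplectic model}

Given a closed connected symplectic six-manifold $(X,\omega)$ with $[\omega]=c_1(X)$ -- a \emph{symplectic Fano} -- one can try to study it through a pencil of anticanonical surfaces. Suppose that $X$ carries a symplectic Lefschetz pencil \cite{Don} whose fibres are Poincar\'e dual to $c_1(X)$. A smooth fibre $F$ has $c_1(F)=0$, and it contains the base locus $C$ as a symplectic curve dual to $[\omega|_F]$. We call the pencil a \emph{K3 pencil} if the pair $(F,C)$ is symplectomorphic to a K\"ahler K3 surface with a smooth complex curve in it. This is a condition on a single fibre. Nothing is assumed about the vanishing cycles or the monodromy, and $X$ is given no complex structure.

We recall how the pencil is encoded in its fibre (see \cite{Au}). Removing a tubular neighbourhood of $C$ from $F$ leaves a Liouville domain $M$. Its boundary is a circle bundle over $C$, and rotating the circles once across a collar defines the \emph{boundary twist} $\delta$. A basis of vanishing cycles consists of Lagrangian spheres $V_1,\dots,V_m\subset M$ whose Dehn twists satisfy
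\begin{equation}\label{relation}
\tau_{V_1}\circ\cdots\circ\tau_{V_m}\ \simeq\ \delta ,
\end{equation}
up to symplectic isotopy fixed near $\partial M$. By Lefschetz's argument $X$ is simply connected, and $H_2(X;\Z)$ is the quotient of $H_2(F;\Z)$ by the classes $[V_i]$.

Now let $b_2(X)=1$, and write $c_1(X)=rH$ with $H$ a generator of $H^2(X;\Z)$ and $r>0$. The class $h=H|_F$ is primitive, and the $[V_i]$ span $h^\perp\otimes\Q$, which has dimension $21$. We define the integer $n\geq1$ by
\begin{equation}\label{degree}
2n\ =\ h^2\ =\ rH^3 .
\end{equation}

\begin{thm}\label{main}
Let $X$ be a symplectic Fano six-manifold with $b_2(X)=1$ which admits a K3 pencil. Then $c_1c_2=24$, and $(r,H^3)$ is one of the following seventeen pairs.
\[
\begin{array}{c|cccc}
r & 1 & 2 & 3 & 4\\ \hline
H^3 & \ 2,4,6,8,10,12,14,16,18,22\ & \ 1,2,3,4,5\ & \ 2\ & \ 1
\end{array}
\]
\end{thm}

\noindent This is exactly the list, due to Fano and Iskovskikh \cite{Is}, of the indices and degrees of complex Fano threefolds of Picard number one. Each entry is realised by a generic anticanonical pencil on such a threefold, so the theorem is sharp.

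\begin{cor}\label{diffeo}
If in addition $H_2(X;\Z)$ is torsion-free, then $X$ and some complex Fano threefold become diffeomorphic after each is summed with a suitable number of copies of $S^3\times S^3$.
\end{cor}

Smith and Thomas \cite{ST} asked whether there are symplectic Fano six-manifolds which are not K\"ahler, and proposed a surgery for making them. There are none in dimension four \cite{Liu}, whilst examples exist in dimension twelve \cite{FP}. The classification results in dimension six known to us, such as \cite{LP,CK}, assume a Hamiltonian group action. Theorem \ref{main} needs no symmetry. It does not settle the question of \cite{ST}: the pencil is a hypothesis, and we do not determine $b_3(X)$. What it shows is that the classical list, including its gap at degree $20$, is already forced by symplectic topology. The statement behind it concerns only the relation (\ref{relation}). Put
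\[
a(1)=\frac16,\qquad a(n)=\frac n{12}\prod_{p\mid n}\Big(1+\frac1p\Big)\quad(n\geq2),
\]
where the product is over primes.

\begin{thm}\label{twists}
Let $F$ be a K3 surface with a primitive ample class $h$ of square $2n$. Let $M$ be the complement of a neighbourhood of a smooth curve in $|rh|$. Suppose that the boundary twist of $M$ is a product (\ref{relation}) of Dehn twists in Lagrangian spheres whose classes span $h^\perp\otimes\Q$. Then
\[
r\cdot a(n)\ \leq\ 1 .
\]
\end{thm}

The number $2\pi a(n)$ is the hyperbolic area of the modular curve which parametrises the mirrors of $F$. Golyshev \cite{Go} discovered that these curves govern the quantum differential equations of the seventeen families. The same values of $n$ appear in the work of Doran, Harder, Novoseltsev and Thompson on K3-fibred Calabi--Yau threefolds \cite{DHNT}. Here the modular curves are used to derive the list.

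The next section carries (\ref{relation}) over to a degenerate K3 surface, using the homological mirror symmetry theorem of Hacking and Keating. After that the argument is algebraic geometry. Sections \ref{sec:twists}--\ref{sec:pencil} show that the relation organises the smoothings of this surface into a pencil. Section \ref{sec:extremal} bounds the singular members of that pencil, and Section \ref{sec:modular} converts the bound into an area.

\section{The mirror model}

From now on $F$, $M$ and the $V_i$ are as in Theorem \ref{twists}. Fukaya categories are exact, $\Z$-graded, $\C$-linear and derived. All functors and tensor products are derived.

Let $U$ be the hyperbolic plane and let $T=U\oplus\langle 2n\rangle$. Each component of the period domain of $T$ is an upper half plane. Consider the isometries of $T$ which preserve a component and act trivially on the discriminant group. By \cite[Theorem 7.1]{Dol} they act through the Fricke group $\Gamma_0^+(n)$, generated by $\Gamma_0(n)$ and $z\mapsto-1/nz$. Write $X_0^+(n)$ for the compactified quotient. The Fricke group is $\mathrm{PSL}_2(\Z)$ if $n=1$, and contains $\Gamma_0(n)$ with index two otherwise. So its orbifold Euler characteristic is $-a(n)$.

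We use the following results of \cite{HK}, stated there in Sections 1.2--1.4. The integers called $(n,k)$ there are our $(r^2n,r)$. Part (a) was conjectured by Lekili and Ueda \cite{LU}.

\begin{thm}[Hacking--Keating]\label{hms}
There is a projective type III K3 surface $Y_0$ with the following properties.
\begin{enumerate}
\item[(a)] The compact Fukaya category of $M$ is equivalent to $\Perf Y_0$. Every line bundle on $Y_0$ corresponds to a graded Lagrangian sphere.
\item[(b)] There is a semistable smoothing of $Y_0$ over $\C[[q]]$ to which all line bundles extend, and it is universal with this property. Its generic fibre is a K3 surface of Picard number $19$ with transcendental lattice $T$. This fibre is pulled back, by $q'=q^r$, from the family of such surfaces near a cusp of $X_0^+(n)$.
\end{enumerate}
\end{thm}

\noindent In particular $Y_0$ is a connected singular surface with normal crossings and trivial dualising sheaf, and $H^1(\OO_{Y_0})=0$.

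It has no non-zero vector fields (compare \cite[Section 5]{Fr}). Indeed, by universality a vector field would extend to the formal family, covering a vector field on the base. The latter vanishes because the period map is not constant. The former then vanishes because a K3 surface has no vector fields. The local-to-global spectral sequence now gives
\begin{equation}\label{hh1}
\HH^1(Y_0)=0 .
\end{equation}

Grade the spheres $V_i$ and regard them as perfect complexes on $Y_0$. They are spherical. Since $\chi(V_i,V_j)=-[V_i]\cdot[V_j]$, their Euler pairings form a matrix of rank $21$. For a spherical object $V$, let $\tw_V(E)$ be the cone of the evaluation map $\RHom(V,E)\otimes V\to E$.

\begin{lem}\label{objects}
If $E$ is a line bundle on $Y_0$, or one of the $V_i$, then
\[
\tw_{V_1}\circ\cdots\circ\tw_{V_m}(E)\ \cong\ E[2].
\]
\end{lem}

\begin{proof}
This is Seidel's calculation \cite[Section 3]{Se1}. Grade the Dehn twists and $\delta$ so that the gradings are trivial near $\partial M$. Then (\ref{relation}) is a relation between graded symplectomorphisms. The complex volume form of $M$ extends across the removed curve with neither zero nor pole, and $\delta$ rotates the normal direction once. Hence, away from its collar, $\delta$ is the shift $[2]$.

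By Theorem \ref{hms}(a), $E$ is a Lagrangian sphere, which the Liouville flow moves off the collar. Finally, $\tau_V(L)\cong\tw_V(L)$ for every closed exact Lagrangian brane $L$, by \cite[Theorem 17.16]{Se2}.
\end{proof}

\begin{lem}\label{family}
There is a smooth connected affine pointed curve $(S,0)$ and a flat projective morphism $\cY\to S$, with $\cY$ smooth, such that:
\begin{enumerate}
\item[(a)] the fibre over $0$ is $Y_0$, and the other fibres $Y_t$ are K3 surfaces;
\item[(b)] the $V_i$ extend to perfect complexes on $\cY$;
\item[(c)] for $t\neq0$, their Mukai vectors $v_i$ span a sublattice of rank $21$ in the Mukai lattice of $Y_t$, with orthogonal complement isometric to $T$;
\item[(d)] the resulting period map $S\to X_0^+(n)$ is non-constant, with ramification index at least $r$ at $0$.
\end{enumerate}
\end{lem}

\begin{proof}
The trace $\Ext^2(V_i,V_i)\to H^2(\OO_{Y_0})$ is Serre dual to the unit map $H^0(\OO_{Y_0})\to\Hom(V_i,V_i)$, so it is an isomorphism. It sends the obstruction to extending $V_i$ by one more order in $q$ to the obstruction to extending its determinant \cite{HT2}. Line bundles extend, and do so uniquely since $H^1(\OO_{Y_0})=0$. So $V_i$ extends to all orders, and then over $\C[[q]]$ by \cite{Lie}.

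Artin approximation gives a projective family over a pointed curve which agrees with the formal family to first order, and to which the $V_i$ and all line bundles on $Y_0$ extend. By universality its completion is the formal family, up to a change of coordinate. Euler pairings are constant in families, so the $v_i$ span a lattice of rank $21$. The rest is Theorem \ref{hms}(b). The monodromy fixes the $v_i$, so it acts trivially on the discriminant group of $T$, and the period map does take values in $X_0^+(n)$.
\end{proof}

\noindent We shall freely replace $S$ by an \'etale neighbourhood of $0$. Write $R=\OO(S)$. We may assume that some $s\in R$ vanishes only at $0$ and has nowhere zero differential, and that the relative dualising sheaf is trivial. We may assume that $\Ext^*(V_i,V_i)=R\oplus R[-2]$. We may also assume that the family is non-trivial to first order at every point of $S$. At $0$ this last property holds because $\cY$ is smooth and $Y_0$ is not.

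\section{A product of twists}\label{sec:twists}

Lemma \ref{objects} concerns objects, and we need a statement about functors. The twist $\tw_{V_i}$ is defined relative to $S$ by a kernel on $\cY\times_S\cY$, and it is an equivalence on every fibre. Let $\Phi$ be the kernel of $\tw_{V_1}\circ\cdots\circ\tw_{V_m}$.

\begin{lem}\label{shift}
After shrinking $S$, we have $\Phi\cong\OO_\Delta[2]$.
\end{lem}

\begin{proof}
Put $\Theta=\Phi[-2]$. Let $L$ be ample on $Y_0$ and let $y\in Y_0$. By Lemma \ref{objects},
\[
\RHom(L^{-k},\Theta(\OO_y))\cong\RHom(L^{-k},\OO_y)=\C\qquad\text{for all }k.
\]
Taking $k$ large shows that the bounded complex $\Theta(\OO_y)$ is a sheaf of length one. So, over a neighbourhood of $0$, the kernel $\Theta$ is a flat family of such sheaves \cite[Lemma 3.31]{Hu}. It is therefore a line bundle on the graph of a morphism $g:\cY\to\cY$ over $S$, and $g$ is invertible because $\Theta$ is. The line bundle is trivial on $Y_0$, since $\Theta(\OO)\cong\OO$ there. Hence it is trivial after shrinking $S$.

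On the Mukai lattice of a smooth fibre, $\Theta$ acts as the product of the reflections in the $v_i$. It therefore fixes their orthogonal complement pointwise, and preserves their span. On the span it is also the identity, because $\chi(\Theta V_i,V_j)=\chi(V_i,V_j)$, as one sees on $Y_0$. An automorphism of a K3 surface acting trivially on cohomology is trivial, so $g=\mathrm{id}$.
\end{proof}

Put $V=\bigoplus V_i$ and $\cB=\RHom(V,V)$. By homological perturbation, and shrinking $S$, we represent $\cB$ by a strictly unital $A_\infty$-category over $R$ with objects $V_i$. Its morphism spaces are free $R$-modules of finite rank, and $\cB(V_i,V_i)=R\oplus R[-2]$. The \emph{directed algebra} $\cA\subset\cB$ has
\[
\cA(V_i,V_j)=\cB(V_i,V_j)\ \ (i<j),\qquad \cA(V_i,V_i)=R\cdot1,\qquad \cA(V_i,V_j)=0\ \ (i>j).
\]
The functor $E\mapsto\RHom(V,E)\otimes_{\cA}V$ has kernel $\cK_S=V^\vee\boxtimes_{\cA}V$ on $\cY\times_S\cY$. The reduced bar resolution presents this as a finite twisted complex, with one term
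\begin{equation}\label{bar}
(V_{i_k}^\vee\boxtimes V_{i_0})\otimes\cA(V_{i_{k-1}},V_{i_k})\otimes\cdots\otimes\cA(V_{i_0},V_{i_1})[k]
\end{equation}
for each chain $i_0<\dots<i_k$. Multiplying out the $m$ cones which define $\Phi$ gives the same complex, together with one copy of $\OO_\Delta$ (see \cite[Section 5]{Se2}). So Lemma \ref{shift} yields an exact triangle
\begin{equation}\label{triangle}
\cK_S\ \stackrel{\ev}{\longrightarrow}\ \OO_\Delta\ \stackrel{\xi}{\longrightarrow}\ \OO_\Delta[2],
\qquad \xi\in\HH^2(\cY/S).
\end{equation}

\begin{lem}\label{xi}
The class $\xi$ acts as zero on each $V_i$, and its restriction $\xi_0\in\HH^2(Y_0)$ is non-zero. The complex $V$ split-generates $\Perf\cY$, and its restriction $V_t$ split-generates $\Perf Y_t$ for every $t\in S$.
\end{lem}

\begin{proof}
The map $\ev$ has a section on $V_i$, given by the identity of $V_i$. This proves the first claim. If $\xi_0$ vanished, the diagonal of $Y_0$ would be a summand of a perfect complex on $Y_0\times Y_0$. This is impossible because $Y_0$ is singular.

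The last claim follows as in \cite{Se1}. If $E$ is perfect, then $\xi^k:E\to E[2k]$ is zero for large $k$. So $E$ is a summand of an iterated extension of shifts of $\cK_S(E)$, and these are built from the $V_i$.
\end{proof}

\noindent Morita invariance \cite{To} and adjunction now give
\begin{equation}\label{morita}
\HH^*(\cB,\cB)=\HH^*(\cY/S),\qquad \HH^*(\cA,\cB)=\Ext^*(\cK_S,\OO_\Delta),
\end{equation}
where Hochschild cohomology is taken over $R$. Restriction from the first group to the second is composition with $\ev$.

A reduced Hochschild cochain of $\cA$ of positive length takes values in morphisms from $V_i$ to $V_j$ with $i<j$. So $\HH^*(\cA,\cB/\cA)=R^m$, concentrated in degree two. It follows that
\begin{equation}\label{inject}
\HH^0(\cA,\cA)=\HH^0(\cA,\cB)=R,\qquad \HH^2(\cA,\cA)\hookrightarrow\HH^2(\cA,\cB).
\end{equation}
The value $R$ comes from (\ref{morita}), since the top cohomology sheaf of $\cK_S$ is $\OO_\Delta$, in degree zero. The same statements hold on each fibre, with $\C$ in place of $R$.

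\section{The directed algebra}

The K3 surfaces $Y_t$ vary, but the directed algebra does not. This is where we use the hypothesis that the spheres span $h^\perp\otimes\Q$. The singularity of $Y_0$ is what makes the conclusion hold at $0$ as well as at the general point.

\begin{prop}\label{constant}
After passing to an \'etale neighbourhood of $0$, there is an isomorphism $\cA\cong A\otimes R$, where $A$ is a directed $A_\infty$-algebra over $\C$.
\end{prop}

\begin{proof}
Let $Z\subset\HH^2(\cY/S)$ be the submodule of classes which act as zero on every $V_i$. We first show that $Z=R\xi$ near $0$.

On a smooth fibre $\HH^2$ has dimension $22$. Serre duality identifies the functional $\alpha\mapsto\mathrm{tr}(\alpha_{V_i})$ on it with the Chern character of $V_i$ \cite{CW}. These Chern characters span a space of dimension $21$. So $Z$ has rank at most one. The exact sequence
\[
\HH^1(Y_0)\longrightarrow\HH^2(\cY/S)\stackrel{s}{\longrightarrow}\HH^2(\cY/S)\longrightarrow\HH^2(Y_0)
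\]
and (\ref{hh1}) show that the finitely generated module $\HH^2(\cY/S)$ is free near $0$. By Lemma \ref{xi}, $\xi$ lies in $Z$ and is not divisible by $s$. Hence it generates $Z$ near $0$.

Now choose bases for the morphism spaces of $\cB$, containing the units. Differentiating the structure constants $\mu_{\cB}$ with respect to $s$ gives a Hochschild cocycle $\partial_s\mu_{\cB}$ of degree two. It has no term of length zero, so its class lies in $Z$ and is a multiple of $\xi$. Since $\xi\circ\ev=0$, this class restricts to zero in $\HH^2(\cA,\cB)$. But the restriction is the image of $\partial_s\mu_{\cA}$. By (\ref{inject}), $\partial_s\mu_{\cA}$ is the coboundary of a reduced cochain $c(s)$ of degree one, with coefficients in $R$.

Directed $A_\infty$-structures on a fixed finite-dimensional graded space form an affine scheme of finite type. The $A_\infty$-isomorphisms between them are given by the action of a linear algebraic group. Its Lie algebra is the space of reduced cochains of degree one, which acts by the coboundary map. Integrating $c(s)$ over a small disc about $0$ shows that $\mu_{\cA}(s)$ stays in one orbit on that disc. Orbits are locally closed, so the same holds on a Zariski neighbourhood of $0$. The map from the group to the orbit is smooth, so $\mu_{\cA}$ lifts to the group \'etale locally.
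\end{proof}

\section{The mirror pencil}\label{sec:pencil}

By Proposition \ref{constant}, $V$ is a left module over the constant algebra $A$. There are adjoint functors between right $A$-modules and complexes on the threefold $\cY$,
\[
j^*P=P\otimes_AV,\qquad j_*E=\RHom(V,E).
\]
The kernel of $j^*j_*$ is the perfect complex $\cK=V^\vee\boxtimes_AV$ on the \emph{absolute} product $\cY\times\cY$. It comes with a map $\ev:\cK\to\OO_\Delta$, and its restriction to $\cY\times_S\cY$ is $\cK_S$.

One should think of $A$ as a noncommutative threefold, and of $j$ as a map to it from $\cY$. The next lemma says that this map is \'etale. The mechanism is the one by which a $\PP$-object becomes spherical in a family over which it does not deform \cite{HT1}.

\begin{lem}\label{etale}
The map $\ev:\cK\to\OO_\Delta$ is an isomorphism over an open neighbourhood of the diagonal in $S\times S$.
\end{lem}

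\begin{proof}
Fix $t\in S$ and let $\cE=\cK|_{Y_t\times\cY}$. Let $u$ be a local parameter at $t$ on the second factor. We work near $Y_t\times Y_t$, and write $\OO_\Delta$ for the structure sheaf of its diagonal.

By (\ref{triangle}), the cone of $u:\cE\to\cE$ has cohomology sheaves $\OO_\Delta$ in degrees $-1$ and $0$, and no others. The long exact sequence and Nakayama's lemma show that $\cH^i(\cE)=0$ for $i\neq-1,0$. Put $N=\cH^0(\cE)$, and let $N[u]$ be the kernel of $u$ on $N$. Then $N/uN=\OO_\Delta$, and there is an exact sequence
\[
0\to\cH^{-1}(\cE)/u\to\OO_\Delta\to N[u]\to0 .
\]
The composite $\OO_\Delta\to N[u]\to N/uN=\OO_\Delta$ is a scalar $\beta$.

Suppose that $\beta=0$. Then $N[u]\subset uN$, so $N/u^2N$ is flat over $\C[u]/u^2$. It is thus a first-order deformation of $\OO_\Delta$, and so is a line bundle on a flat deformation of the diagonal. That deformation is the graph of an isomorphism from $Y_t\times\mathrm{Spec}\,\C[u]/u^2$ to the first-order neighbourhood of $Y_t$ in $\cY$. We have excluded this possibility.

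So $\beta\neq0$. Then $\OO_\Delta\to N[u]$ is injective, which gives $\cH^{-1}(\cE)=0$. Also $N[u]\to N/uN$ is surjective, which gives $N=N[u]=\OO_\Delta$. Hence $\ev$ restricts to an isomorphism on $Y_t\times\cY$ near $Y_t\times Y_t$. The support of its cone therefore misses $Y_t\times Y_t$, for every $t$. The image of this support in $S\times S$ is closed, and the lemma follows.
\end{proof}

Write $B_t=\RHom(V_t,V_t)$. We write $V|_t$ for $V_t$ regarded as a complex on $\cY$, so that $j_*(V|_t)=B_t$. We now exhibit the $B_t$ as the members of an anticanonical pencil on $A$. Seidel has constructed such \emph{noncommutative pencils} by Floer theory \cite{Se3}, and the picture is his. We derive what we need directly from (\ref{triangle}).

\begin{prop}\label{pencil}
There is an \'etale morphism $f:S\to\PP^1$ such that, for every $t\in S$,
\begin{equation}\label{fibres}
j^*B_t\ \cong\bigoplus_{f(t')=f(t)}V|_{t'}
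\end{equation}
as left $A$-modules. Under this isomorphism the natural map $V\to j^*B_t$ is restriction. Moreover, if $f(t)=f(t')$, then any map of $A$-bimodules $B_t\to B_{t'}$ commuting with the maps from $A$ is an isomorphism.
\end{prop}

\begin{proof}
Let $K=\Hom_\C(A,\C)[-3]$. It is an invertible bimodule, so its endomorphisms are $\HH^0(A,A)=\C$.

Relative Serre duality identifies $\cB$ with its $R$-dual shifted by $[-2]$. Dualising $\cA\to\cB$ therefore gives a bimodule map $\cB\to K[1]\otimes R$. This vanishes on $\cA$, since directedness forces the Hochschild cohomology of $A$ with coefficients in $\Hom_\C(A,\C)$ to lie in degree zero. The induced map on $\cB/\cA$ is an isomorphism, by Serre duality for each pair $V_i,V_j$. We obtain an exact triangle
\begin{equation}\label{divisor}
K\otimes R\ \stackrel{\sigma}{\longrightarrow}\ \cA\ \longrightarrow\ \cB .
\end{equation}
Here $\sigma\in W\otimes R$, where $W$ is the space of bimodule maps $K\to A$.

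Tensor (\ref{divisor}) with $V$ over $\cA$. The second map becomes $V\to\cB\otimes_{\cA}V=\cK_S(V)$, which is split by $\ev$. By (\ref{triangle}) the complementary summand is $V[1]$. Hence $K\otimes_AV\cong V$ as left $A$-modules. The endomorphisms of this module are $\HH^0(\cA,\cB)=R$. So each $w\in W$ acts on $V$ by a function $\ell(w)\in R$. Applying $\Hom(K,-)$ to (\ref{divisor}) at a point $t'$ shows that
\[
\ell(w)(t')=0\quad\Longleftrightarrow\quad w\in\C\,\sigma_{t'} .
\]

Since $B_t$ is the cone of $\sigma_t$, the complex $j^*B_t$ is the cone of $\ell(\sigma_t):V\to V$. Because $V_t$ generates, $\cK$ is therefore non-zero on $Y_t\times Y_{t'}$ exactly when $\sigma_t\in\C\sigma_{t'}$. By Lemma \ref{etale}, this never happens for distinct points $t,t'$ in a small disc about any given point of $S$. It follows that $\sigma_t\neq0$ for all $t$, and that $w\mapsto\ell(w)(t)$ is a non-zero functional with kernel $\C\sigma_t$. Thus $\dim W=2$, and $f(t)=[\sigma_t]$ defines a morphism to $\PP(W)=\PP^1$. This morphism is locally injective in the analytic topology, so it is \'etale. The zero scheme of $\ell(\sigma_t)$ is $f^{-1}(f(t))$, which proves (\ref{fibres}).

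Finally, a map $B_t\to B_{t'}$ under $A$ extends to a morphism of the triangles (\ref{divisor}). On $K$ this morphism is a scalar $c$ with $c\,\sigma_{t'}=\sigma_t$. So $c\neq0$, and the map is an isomorphism.
\end{proof}

\section{Extremality}\label{sec:extremal}

Choose a non-empty affine open set $P\subset\PP^1$ and a connected finite \'etale Galois cover $S'\to P$ which factors through $S\setminus\{0\}$. Let $G$ be its group. In this section $\cY$, $V$ and $\cK$ denote the pullbacks to $S'$. Lemma \ref{etale} and Proposition \ref{pencil} continue to hold. Let $\bM$ be the local system on $S'$ formed by the Mukai lattices of the fibres, with its Hodge structure. Let $\bT\subset\bM$ be the orthogonal complement of the $v_i$.

The support of $\cK$ lies over the graphs of the elements of $G$, which are disjoint. So
\[
\cK=\bigoplus_{g\in G}\cK_g,\qquad \cK_1=\OO_\Delta ,
\]
where $\cK_g$ is supported on the smooth divisor $D_g=\bigcup_tY_t\times Y_{gt}$ in $\cY\times\cY$. By d\'evissage, $\cK_g$ defines a class in $K_0(D_g)$. Its fibrewise Mukai vector is integral \cite[Lemma 10.6]{Hu}. It gives a locally constant family of morphisms of Hodge structures
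\[
\kappa_g:\bM_t\longrightarrow\bM_{gt}.
\]

\begin{lem}\label{descent}
The maps $\kappa_g$ are isometries. They fix every $v_i$ and define an action of $G$ on $\bM$.
\end{lem}

\begin{proof}
By (\ref{fibres}), $\cK_g$ takes $V_i|_t$ to $V_i|_{gt}$. So $\kappa_g$ fixes $v_i$.

The unit $\mathrm{id}\to j_*j^*$ gives a map of kernels $\cK\to\cK\circ\cK$, with components
\[
\cK_{g'g}\longrightarrow\cK_{g'}\circ\cK_g .
\]
We claim that these are isomorphisms. It is enough to check this on the objects $V|_t$, since $V_t$ generates $\Perf Y_t$. There the map is $j^*$ applied to the unit
\[
B_t\longrightarrow j_*j^*B_t=\bigoplus_{g}B_{gt}.
\]
Each component $B_t\to B_{gt}$ of the unit is a bimodule map under $A$. It is an isomorphism by Proposition \ref{pencil}, and the claim follows. For kernels pushed forward from the $D_g$, convolution is computed fibrewise. Hence $\kappa_{g'}\kappa_g=\kappa_{g'g}$, and $\kappa_1=\mathrm{id}$.

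As $t$ varies in a disc, the line $H^{2,0}(Y_t)$ sweeps out an open subset of the conic of isotropic lines in $\PP(T\otimes\C)$. The flat map $\kappa_g$ preserves these lines. So it maps $\bT_t$ isomorphically to $\bT_{gt}$, multiplying the form by a rational number. The two lattices have rank three and the same discriminant, so this number is $1$. On the span of the $v_i$ the map is clearly an isometry too.
\end{proof}

Thus $\bT$ descends to a polarised variation of Hodge structure on $P$, which we again call $\bT$. Its monodromy acts trivially on the discriminant group, because the $v_i$ descend as well. By Borel's extension theorem its period map extends to a morphism
\[
\varphi:\PP^1\longrightarrow X_0^+(n).
\]
The period map of Lemma \ref{family} is $\varphi\circ f$, and $f$ is \'etale at $0\in S$. Therefore
\begin{equation}\label{lower}
\deg\varphi\ \geq\ r .
\end{equation}

For $p\in\PP^1$, let $d_p$ be the codimension in $T\otimes\Q$ of the subspace fixed by the local monodromy at $p$. The following argument is a version of the decomposition of the diagonal of Bloch and Srinivas \cite{BS}. Its conclusion is essentially the \emph{extremality} that Golyshev expects of the local systems mirror to Fano threefolds; see \cite{CCGGK}.

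\begin{prop}\label{extremal}
We have $\sum_pd_p\leq6$.
\end{prop}

\begin{proof}
Let $v(\cK)=\mathrm{ch}(\cK)\sqrt{\mathrm{td}(\cY\times\cY)}$, and consider the map
\[
H^*_c(\cY;\Q)\longrightarrow H^*(\cY;\Q),\qquad
\alpha\longmapsto p_{2*}\big(p_1^*\alpha\cup v(\cK)\big).
\]
By (\ref{bar}), the class of $\cK$ is an integer combination of the classes $V_i^\vee\boxtimes V_j$. So $v(\cK)$ is a sum of exterior products of classes of even degree, and the map vanishes on classes of odd degree.

We compute the same map using $\cK=\bigoplus\cK_g$. The fibres of $\cY\to S'$ have no odd cohomology, so the Leray spectral sequence gives
\[
H^{\mathrm{odd}}_c(\cY;\Q)=H^1_c(S';\bM_\Q),\qquad H^{\mathrm{odd}}(\cY;\Q)=H^1(S';\bM_\Q).
\]
The normal bundle of $D_g$ is pulled back from an affine curve, so its Todd class is trivial. By Grothendieck--Riemann--Roch, $\cK_g$ therefore acts on $H^1_c(S';\bM_\Q)$ by $\kappa_g$, followed by the natural map to $H^1(S';\bM_\Q)$. On $G$-invariant classes, the sum over $g$ is $|G|$ times the natural map.

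Since $\bT_\Q$ is a summand of $\bM_\Q$, we conclude that
\[
H^1_c(P;\bT_\Q)\longrightarrow H^1(P;\bT_\Q)
\]
is zero. The image of this map is $H^1(\PP^1;\iota_*\bT_\Q)$, where $\iota:P\to\PP^1$ is the inclusion and $\iota_*$ is the ordinary direct image. So the Euler characteristic of $\iota_*\bT_\Q$ is non-negative. That Euler characteristic is $3\cdot2-\sum_pd_p$.
\end{proof}

\section{Modular curves}\label{sec:modular}

It remains to compare Proposition \ref{extremal} with the Riemann--Hurwitz formula for $\varphi$.

\begin{proof}[Proof of Theorem \ref{twists}]
For $p\in\PP^1$, let $e_p$ be the ramification index of $\varphi$. Let $m_p$ be the order of the stabiliser in $\Gamma_0^+(n)$ associated with $\varphi(p)$, with $m_p=\infty$ at a cusp. Put $\theta_p=e_p/m_p\geq0$. The orbifold Riemann--Hurwitz formula reads
\[
a(n)\deg\varphi\ =\ -2+\sum_p(1-\theta_p).
\]
The image in $\Gamma_0^+(n)$ of the local monodromy at $p$ is the $e_p$-th power of a generator of that stabiliser. There are three cases.
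\begin{itemize}
\item If $d_p=0$, the monodromy is trivial, so $\theta_p$ is a positive integer.
\item If $d_p=1$, the monodromy is an isometry fixing a hyperplane, hence a reflection. It has order two, so $2\theta_p$ is a positive integer.
\item If $d_p\geq2$, we use only that $\theta_p\geq0$.
\end{itemize}
In each case $1-\theta_p\leq d_p/2$. By (\ref{lower}) and Proposition \ref{extremal},
\[
r\cdot a(n)\ \leq\ a(n)\deg\varphi\ \leq\ -2+\tfrac12\sum_pd_p\ \leq\ 1 .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{main} and Corollary \ref{diffeo}]
Since $c_1(F)=0$, the Whitney formula gives $c_1c_2(X)=c_2(F)=24$.

Theorem \ref{twists} applies to the fibre of the pencil. For $n\geq12$ we have $a(n)>n/12\geq1$. The remaining values are as follows; the last row lists the $r$ with $r\cdot a(n)\leq1$ which divide $2n$, as (\ref{degree}) requires.
\[
\begin{array}{c|ccccccccccc}
n&1&2&3&4&5&6&7&8&9&10&11\\ \hline
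12\,a(n)&2&3&4&6&6&12&8&12&12&18&12\\
r&1,2&\,1,2,4\,&\,1,2,3\,&\,1,2\,&\,1,2\,&1&1&1&1&\text{none}&1
\end{array}
\]
Substituting $H^3=2n/r$ gives the seventeen pairs.

For the corollary, $X$ is simply connected with torsion-free homology. Its cubic form, its class $w_2=rH\bmod2$, and its Pontryagin number $p_1\cdot H=r^2H^3-48/r$ agree with those of a complex Fano threefold with the same $(r,H^3)$. By Wall \cite{Wa} and Jupp \cite{Ju}, these invariants determine the manifold up to summands $S^3\times S^3$.
\end{proof}

Equality holds in Theorem \ref{twists} for $\PP^3$, for the quadric, and for the threefolds with $(r,H^3)=(2,5)$ and $(1,22)$, among others. Applied to an algebraic pencil, the argument reproves the numerical part of Iskovskikh's classification for threefolds carrying such a pencil, with no appeal to lines or birational geometry.

The hypothesis on the span of the spheres cannot be dropped. The blow-up of $\PP^3$ along a general curve of degree six and genus three is a Fano threefold with $c_1^3=20$ and $b_2=2$. Its anticanonical pencils give a relation (\ref{relation}) with $(n,r)=(10,1)$. For $r=1$ and $n=10$ or $n\geq12$, Theorem \ref{twists} says that the twists in \emph{every} such relation fix a common non-zero class in $h^\perp$.

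In the language of singularities, $X\setminus F$ is a filling of the link of the cone over $(F,rh)$. The cone over a general primitively polarised K3 surface of genus $n+1$ is smoothable exactly when $n\leq9$ or $n=11$ \cite{CS}. Theorem \ref{main} is a symplectic counterpart of that statement, for fillings with $b_2=0$ which come from a pencil.

When $b_2(X)>1$ the proof stops at Proposition \ref{constant}. The spheres then span less, and the direction $\xi$ along which the directed algebra is constant need not be tangent to the family $\cY$. When $b_2(X)=1$, the number $b_3(X)$ depends on the number of vanishing cycles, and our argument sees only the smooth members of the mirror pencil and the fibre $Y_0$.

\begin{ques}
Is $c_1^3$ bounded for symplectic Fano six-manifolds with a K3 pencil and arbitrary $b_2$? When $b_2=1$, do $r$ and $n$ determine the number of Dehn twists in (\ref{relation})?
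\end{ques}

\noindent A positive answer to the second question would remove the summands $S^3\times S^3$ from Corollary \ref{diffeo}. A negative one would produce a symplectic Fano six-manifold which is not K\"ahler.

\end{document}
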